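\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=red]{hyperref}

\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sJ}{\mathcal{J}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\et}{{\operatorname{\acute{e}t}}}
\newcommand{\nr}{{\operatorname{nr}}}
\newcommand{\tors}{{\operatorname{tors}}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Spec}{\operatorname{Spec}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemme}{Lemma}
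\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rque}{Remark}
\newtheorem{qn}{Question}

\begin{document}

\title{Torsion $1$-cycles on very general Calabi--Yau fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The Chow group of $1$-cycles on a very general sextic fourfold contains a direct sum of infinitely many copies of $\Q/\Z$. So does that of the product of any projective K3 surface with a very general quartic surface. These varieties are simply connected, and their cohomology is torsion-free and lies in even degrees. The torsion is detected by an analogue for cycles of the group of components of a N\'eron model.
\end{abstract}
\maketitle

\section*{Introduction}

Let $X$ be a smooth projective complex variety, and let
\[A_r(X)\subset CH_r(X)\]
be the divisible group of algebraically trivial classes of dimension $r$. Cohomology controls the torsion of Chow groups in three cases: divisors, $0$-cycles \cite{roitman} and cycles of codimension $2$ \cite{ms}. If $H^*(X,\Z)$ is torsion-free and vanishes in odd degrees, these three groups have no torsion. The first group on which such theorems say nothing is $CH_1$ of a fourfold.

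One may therefore ask whether $CH_1(X)$ is torsion-free when $X$ is a very general hypersurface in $\P^5$, or a product of two K3 surfaces. The answer is no in both cases.

\begin{thm}\label{t1} Let $X$ be one of the following fourfolds:
\begin{itemize}
\item[a)] a very general hypersurface of degree $6$ in $\P^5$;
\item[b)] the product $S\times S'$ of an arbitrary projective K3 surface $S$ with a very general quartic surface $S'\subset \P^3$.
\end{itemize}
Then $A_1(X)_\tors$ is the direct sum of a countably infinite number of copies of $\Q/\Z$. In particular, $CH_1(X)$ has infinitely many elements of order $n$ for every $n\ge 2$.
\end{thm}

Here it is enough that the coefficients of the equation be algebraically independent over $\Q$ in a), and over a countable field of definition of $S$ in b). As $X$ has no odd cohomology, all these cycles vanish in Deligne cohomology. They are accounted for by unramified cohomology:

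\begin{cor}\label{c1} For $X$ as in Theorem \ref{t1} and $n\ge 2$, the group $H^4_\nr(X,\Z/n)$ is infinite.
\end{cor}

\begin{proof} The Beilinson--Lichtenbaum conjecture, proven in \cite{voe}, gives an exact sequence
\[H^4_\nr(X,\mu_n^{\otimes 3})\to H^5(X,\Z/n(3))\to H^5_\et(X,\mu_n^{\otimes 3})=0.\]
The Bockstein map sends the middle term, a motivic cohomology group, onto the $n$-torsion of $H^6(X,\Z(3))=CH_1(X)$.
\end{proof}

Complex varieties with infinite $l$-torsion in a Chow group were discovered by Schoen \cite{schoen1,schoen2}. Rosenschon--Srinivas \cite{rs} reached almost all primes $l$, and Totaro \cite{totaro} all of them. Their examples are products $W\times E$ with $E$ an elliptic curve. Schreieder \cite{schreieder} and Alexandrou \cite{alexandrou} replaced $E$ by a surface with torsion in its N\'eron--Severi group, and obtained infinite torsion in Griffiths groups. In all these constructions, the torsion cycles are exterior products with a torsion line bundle on one factor. The fourfolds of Theorem \ref{t1} carry no such line bundle. We know of no earlier example of a very general hypersurface with torsion cycles not explained by its intermediate Jacobian.

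The proof goes by degeneration. Let $k$ be an algebraically closed field of characteristic $0$, let $R=k[[t]]$, and let $R_e=k[[s]]$ with $s^e=t$. Write $K$ and $K_e$ for the fields of fractions, so that $\bar K=\bigcup K_e$. Let $\bar\sX$ be a flat projective $R$-scheme with smooth geometric generic fibre $X$. Let $\sX\subset \bar\sX$ be a regular open subscheme whose closed fibre is the sum of two smooth divisors $Z_0,Z_1$, meeting transversally along $Y$. Let $i_0,i_1$ be the inclusions of $Y$ in $Z_0,Z_1$, and put
\[Q_r(Y)=\Coker\big(i_0^*+i_1^*:CH_{r+1}(Z_0)\oplus CH_{r+1}(Z_1)\to CH_r(Y)\big).\]

An $r$-cycle $w$ on $X$ is defined over some $K_e$. Restrict it to $\sX\otimes K_e$ and take its closure $\bar w$ in $\sX\otimes R_e$. Intersecting with the pull-back of the Cartier divisor $Z_1$ gives an $r$-cycle $Z_1\cdot \bar w$ on the closed fibre. We write $(Z_1\cdot \bar w)_Y$ for the sum of those of its terms which lie in $Y$.

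\begin{thm}\label{t2} a) The rule $w\mapsto (Z_1\cdot \bar w)_Y\otimes 1/e$ defines a homomorphism
\[\tau:CH_r(X)\to Q_r(Y)\otimes \Q/\Z.\]
b) We have $\tau(A_r(X)_\tors)=\tau(A_r(X))$.
\end{thm}

When $X$ is a curve, $\tau$ is essentially the map to the groups of components of the N\'eron models of its Jacobian. Degenerations were used to detect torsion on products in \cite{schoen1} and \cite{schreieder}. The map $\tau$ is also a close relative of the refined specialisation of Pavic and Schreieder \cite{ps}, which Lange \cite{lange} recently applied to cycles of positive dimension.

Theorem \ref{t2} is proven in Section \ref{s1}. For Theorem \ref{t1}, the variety $Y$ is an open subset of a quintic threefold in case a), and of the product of $S$ with an elliptic curve in case b). In Section \ref{s2} we find curves $\Gamma\subset Y$ such that $\Gamma\otimes \Q/\Z\subset \tau(A_1(X))$. Section \ref{s3} shows that these curves are far from being divisible, by the method of Bloch and Esnault \cite{be}. Section \ref{s4} concludes.

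Our cycles are algebraically trivial, so they give no information on Griffiths groups. The argument also leaves the following cases open.

\begin{qn} Is $CH_1(X)$ torsion-free when $X$ is a very general hypersurface of degree $\ge 7$ in $\P^5$, or the Hilbert square of a K3 surface?
\end{qn}

\section{Proof of Theorem \ref{t2}}\label{s1}

We use intersection theory over $R_e$ as in \cite[\S 20.1]{fulton}. Replacing $e$ by $ee'$ replaces $\bar w$ by its pull-back under a finite flat map of degree $e'$. By the projection formula, this multiplies the cycle $Z_1\cdot \bar w$ by $e'$. So $\tau$ is well defined on cycles, and a) follows from:

\begin{lemme}\label{l1} The class of $(Z_1\cdot \bar w)_Y$ in $Q_r(Y)/e$ depends only on the class of $w$ in $CH_r(\sX\otimes K_e)$.
\end{lemme}

\begin{proof} We may assume $e\ge 2$. Choose local equations $x$ of $Z_1$ and $y$ of $Z_0$ with $xy=t$. On $\sX\otimes R_e$ we have $xy=s^e$. Let
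\[\pi:\sX'\to \sX\otimes R_e\]
be the blow-up of the ideal $(x,s)$, and let $B$ be the Cartier divisor of $\sX'$ defined by this ideal. Where $x$ is invertible the ideal is trivial, and where $y$ is invertible it is generated by $s$. Hence $\pi$ is an isomorphism outside $Y$, and the Cartier divisor
\[D=\pi^*Z_1-eB\]
has its support in $\pi^{-1}(Y)$. The scheme $\sX'$ is covered by the open set $U_s$ on which $s$ is an equation of $B$, and the open set $U_x$ on which $x$ is one. An equation of $D$ is $y^{-1}$ on $U_s$, and $x^{1-e}$ on $U_x$.

Consider the map $\gamma\mapsto \pi_*(D\cdot\gamma)$ on the Chow group of cycles of relative dimension $r$ of $\sX'$, with values in $CH_r(Y)$. We claim that its composite with $CH_r(Y)\to Q_r(Y)/e$ kills every subvariety $V'$ of dimension $r+1$ of the closed fibre. There are three cases.

\begin{itemize}
\item $V'\subset \pi^{-1}(Y)$. Then, modulo $e$,
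\[\pi_*(D\cdot V')\equiv c_1(\sO(Z_1))\cap \pi_*V'=i_0^*i_{0*}\pi_*V'.\]
\item $V'$ is the strict transform of $V\subset Z_0$, with $V\not\subset Y$. On $V'$ the function $s$ vanishes identically and $x$ does not, so $V'\subset U_x$. Thus $\pi_*(D\cdot V')=(1-e)\,i_0^*V$.
\item $V'$ is the strict transform of $V\subset Z_1$, with $V\not\subset Y$. On $V'$ the function $x$ vanishes identically and $y$ does not. Since $y=x^{e-1}(s/x)^e$ on $U_x$, we get $V'\subset U_s$. Thus $\pi_*(D\cdot V')=-i_1^*V$.
\end{itemize}

By the localisation sequence, our map induces a homomorphism $CH_r(\sX\otimes K_e)\to Q_r(Y)/e$. To evaluate it, let $w'$ be the closure of $w$ in $\sX'$. There is an equality of cycles
\[\pi_*(D\cdot w')=Z_1\cdot \bar w-e\,\pi_*(B\cdot w').\]
Its left side is supported on $Y$, so it is congruent to $(Z_1\cdot \bar w)_Y$ modulo $e$.
\end{proof}

Now for b). An element of $A_r(X)$ has the form $\Delta_*\alpha$, where $\alpha$ is a point of the Jacobian $J$ of a smooth projective connected curve and $\Delta$ is a correspondence \cite[Ex. 10.3.2]{fulton}. Choose $e$ such that all these data are defined over $K_e$ and the curve has a $K_e$-point. Then $\tau\circ\Delta_*$ is killed by $e$ on $J(K_e)$, so it vanishes on every divisible subgroup.

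Let $\sN^0$ be the identity component of the N\'eron model of $J$ over $R_e$. Multiplication by any $n\ge 1$ is \'etale on $\sN^0$ and surjective on its closed fibre. As $R_e$ is strictly henselian, $\sN^0(R_e)$ is divisible. It has finite index in $J(K_e)$, so it has a finite complement. Writing $\alpha=\alpha_0+\alpha_1$ with $\alpha_0\in \sN^0(R_e)$ and $\alpha_1$ torsion, we get $\tau(\Delta_*\alpha)=\tau(\Delta_*\alpha_1)$.\qed

\section{Sliding curves}\label{s2}

Let $A=k[[a,b]]$, viewed as an $R$-algebra through $t=ab$.

\begin{defn}\label{d1} An integral curve $\Gamma\subset Y$ \emph{slides} if there are a flat projective curve $\sC$ over $A$ with reduced closed fibre, an $R$-morphism $f:\sC\to \bar\sX$ and a component $C$ of the closed fibre of $\sC$ such that:
\begin{itemize}
\item[(i)] $f$ maps $C$ birationally onto the closure of $\Gamma$, and maps the generic point of no other component into $Y$;
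\item[(ii)] $a$ is an equation of $f^*Z_1$ at the generic point of $C$.
\end{itemize}
\end{defn}

\begin{lemme}\label{l2} If $\Gamma$ slides, then $\tau(A_1(X)_\tors)$ contains $\Gamma\otimes \Q/\Z$.
\end{lemme}

\begin{proof} For a rational number $u=j/e$ with $0<u<1$, consider the map of $R$-algebras
\[A\to R_e,\qquad a\mapsto s^j,\quad b\mapsto s^{e-j}.\]
Let $w_u=f_*[\sC\otimes_A K_e]$. By flatness, $\bar w_u$ is the restriction of $f_*[\sC\otimes_AR_e]$ to $\sX\otimes R_e$. By (ii), $C$ has multiplicity $j$ in the pull-back of $Z_1$ to $\sC\otimes_A R_e$. So (i) and the projection formula give
\[\tau(w_u)=\Gamma\otimes u.\]

The rings $A\otimes_RR_e=A[s]/(s^e-ab)$ are domains, hence so is $A\otimes_R\bar K$. Over the latter, $(\sC,f)$ comes from a flat family over a finitely generated $\bar K$-subalgebra. Thus the $w_u$ are members of a family of cycles parametrised by an integral $\bar K$-variety, and $w_u-w_{u'}\in A_1(X)$. The differences $u-u'$ exhaust $\Q/\Z$, and Theorem \ref{t2} b) applies.
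\end{proof}

We now fix the degenerations which will be used in the rest of the paper. In the two cases of Theorem \ref{t1}, we choose an integer $N$, a field $k$ and a smooth form $g\in k[x_0,\dots,x_{N-1}]$ of degree $N$ as follows.

\begin{itemize}
\item[a)] $N=5$; $g$ is the generic quintic form over $\C$; $k$ is an algebraic closure of the field generated over $\C$ by its coefficients.
\item[b)] $N=3$; $g$ is a Weierstrass equation of an elliptic curve over $\C(j)$ with invariant $j$; $k$ is an algebraic closure of $\C(j)$. We write $E$ for this curve over $k$.
\end{itemize}

Let $k_0\subset k$ be a countable algebraically closed subfield containing the coefficients of $g$ and, in case b), the given field of definition of $S$. Let $F\in k[x_0,\dots,x_N]$ be a form of degree $N+1$ whose coefficients are algebraically independent over $k_0$. Put $G=g+x_N^N$, and let $\sW\subset \P^N_R$ be the hypersurface
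\begin{equation}\label{eq1}
x_NG=tF.
\end{equation}

We take $\bar\sX=\sW$ in case a) and $\bar\sX=S\times_\C\sW$ in case b). The closed fibre is the union of the smooth varieties $\bar Z_0=\{G=0\}$ and $\bar Z_1=\{x_N=0\}$. They meet transversally along a threefold $\bar Y$, which is the quintic $\{g=0\}\subset\P^4_k$ in case a) and $S\times_\C E$ in case b). Let $\sX\subset\bar\sX$ be the open set $\{F\ne 0\}$. It satisfies the hypotheses of Theorem \ref{t2}, since $t=x_NG/F$ there. We use the same letter for a curve in $\bar Y$ and for its intersection with $Y$.

\begin{prop}\label{p1} In case a), every smooth rational curve $\Gamma\subset \bar Y$ with normal bundle $\sO(-1)^2$ slides.
\end{prop}

\begin{proof} Let $d=\deg\Gamma$, and let $V_m$ be the space of binary forms of degree $m$. Parametrise $\Gamma$ by $\varphi_0\in V_d^6$. Being rigid, $\Gamma$ is defined over $k_0$, so $F(\varphi_0)$ has simple zeros. We may therefore write
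\[F(\varphi_0)=\xi_0\eta_0\]
with $\xi_0\in V_d$ and $\eta_0\in V_{5d}$ coprime. Consider the system
\begin{equation}\label{eq2}
x_5(\varphi)=a\xi,\qquad G(\varphi)=b\eta,\qquad F(\varphi)=\xi\eta
\end{equation}
in the unknowns $(\varphi,\xi,\eta)\in V_d^6\times V_d\times V_{5d}$. For $a=b=0$ it has the solution $(\varphi_0,\xi_0,\eta_0)$. Its differential there, with respect to the unknowns, is
\begin{equation}\label{eq3}
(\dot\varphi,\dot\xi,\dot\eta)\mapsto\big(x_5(\dot\varphi),\ dG(\dot\varphi),\ dF(\dot\varphi)-\dot\xi\eta_0-\xi_0\dot\eta\big),
\end{equation}
with values in $V_d\times V_{5d}\times V_{6d}$.

Since $\bar Y$ is smooth, the map of bundles on $\P^1$
\[(x_5,dG):\sO(d)^6\to \sO(d)\oplus\sO(5d)\]
is surjective, and its kernel is an extension of $\varphi_0^*T_{\bar Y}$ by $\sO$. This kernel has a filtration with quotients $\sO$, $\sO(2)$ and $\sO(-1)^2$, so its $H^1$ vanishes. Hence the first two entries of \eqref{eq3} can be chosen freely. The map $(\dot\xi,\dot\eta)\mapsto \dot\xi\eta_0+\xi_0\dot\eta$ goes from dimension $6d+2$ to dimension $6d+1$, and its kernel is a line because $\xi_0,\eta_0$ are coprime. So \eqref{eq3} is surjective.

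By Hensel's lemma, $(\varphi_0,\xi_0,\eta_0)$ lifts to a solution of \eqref{eq2} with coefficients in $A$. Then $x_5(\varphi)G(\varphi)=abF(\varphi)$, so $\varphi$ defines an $R$-morphism $\P^1_A\to \bar\sX$. Condition (i) of Definition \ref{d1} is clear, and (ii) follows from the first equation of \eqref{eq2}.
\end{proof}

\begin{rque} One dimension lower, $\bar Y$ is a quartic surface. A smooth rational curve on it has normal bundle $\sO(-2)$, and the lifting argument fails. This agrees with the absence of torsion on the very general quintic threefold, recalled in the proof of Proposition \ref{p3}.
\end{rque}

\begin{prop}\label{p2} In case b), the graph of every morphism $\varphi:E\to S_k$ slides.
\end{prop}

\begin{proof} We first construct plane sections of $\sW$ with two nodes. Write $x=(x_0,x_1,x_2)$. The form $F(x,0)$ has $12$ simple zeros on $E$. Let $p_1$ be one of them. At most $5$ points $p\in E$ satisfy $2p_1+p=0$ or $p_1+2p=0$. So there is a second zero $p_2$ such that the line $\{\xi_0=0\}$ through $p_1$ and $p_2$ meets $E$ in three distinct points.

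Complete $\xi_0$ to a basis $\xi_0,\xi_1,\xi_2$ of the linear forms in $x$. Over $A[[\lambda_1,\lambda_2]]$, put $\xi=\xi_0+\lambda_1\xi_1+\lambda_2\xi_2$ and
\[P=\xi\, G(x,a\xi)-b\,F(x,a\xi).\]
We work in an affine chart containing $p_1$ and $p_2$. Modulo the maximal ideal, $P$ equals $\xi_0g$, which has a nondegenerate critical point at $p_i$. This lifts to a unique critical point of $P$. Let $c_i\in A[[\lambda_1,\lambda_2]]$ be the critical value.

For $b=0$, the critical point is the common zero of $\xi$ and $G(x,a\xi)$ near $p_i$, and $c_i=0$. Hence $c_i=bc'_i$. The derivative $\partial c_i/\partial b$ is the value of $\partial P/\partial b$ at the critical point, so
\[c'_i|_{a=b=0}=-F(p_i(\lambda),0),\]
where $p_i(\lambda)$ is the point of $E\cap\{\xi=0\}$ near $p_i$. The map $\lambda\mapsto(p_1(\lambda),p_2(\lambda))$ is an isomorphism onto the formal neighbourhood of $(p_1,p_2)$ in $E\times E$, and $F(x,0)$ is a local coordinate on $E$ at each $p_i$. So the equations $c'_1=c'_2=0$ have a solution with $\lambda_1,\lambda_2$ in the maximal ideal of $A$. We substitute it in $\xi$ and $P$.

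The result is a flat family of plane quartics $\{P=0\}$ over $A$, which is nodal along two sections through $p_1$ and $p_2$. The rule $x\mapsto (x,a\xi)$ maps it to $\sW$. Separating the branches along these two sections gives a flat projective curve $\sC$ over $A$, with an $R$-morphism $\psi:\sC\to \sW$. The closed fibre of $\sC$ is the union of $E$ and a line, meeting at one point. Contracting this rational tail gives a morphism $\sC\to \sE$, where $\sE$ is an elliptic curve over $A$ with closed fibre $E$.

Next we extend $\varphi$ to $\sE$. It spreads out to a $\C$-morphism $\sE_V\to S$, where $\sE_V$ is an elliptic curve over a complex curve $V$ which is \'etale over the $j$-line minus $\{0,1728\}$. The invariant $j(\sE)\in A$ determines a lift of $\Spec k\to V$ to $\Spec A\to V$. The pull-back of $\sE_V$ is a deformation of $E$ with the same invariant as $\sE$. It is isomorphic to $\sE$ as a deformation, since $A$ is strictly henselian and $j\neq 0,1728$. We obtain a $\C$-morphism $\Phi:\sC\to \sE\to S$ which restricts to $\varphi$ on $E$.

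Take $f=(\Phi,\psi)$ and $C=E$ in Definition \ref{d1}. The image of the rational tail is not contained in $\bar Y$, which gives (i). We have $\psi^*x_3=a\xi$, and $\xi_0$ does not vanish on $E$ identically, which gives (ii).
\end{proof}

\section{Non-divisibility on the double locus}\label{s3}

In both cases, $\bar Y$ is the geometric generic fibre of a smooth projective family over a smooth connected complex variety $U$. The fibres have torsion-free cohomology. Let $\bH$ be the variation of integral Hodge structure on $U$ with fibre
\[H^3(\bar Y,\Z)\ \text{ in case a)},\qquad \big(H^2(S,\Z)/\NS(S)\big)\otimes H^1(E,\Z)\ \text{ in case b)}.\]
Let $\sJ\to U$ be its family of intermediate Jacobians. A homologically trivial class $z\in CH_1(\bar Y)$ spreads out over a connected \'etale $U$-scheme $V$ with $\C(V)\subset k$. It defines a normal function $\nu_z:V\to \sJ$, and hence a class $c(z)\in H^1(V,\bH)$. This class is the component of the class of the spread cycle given by the Leray spectral sequence \cite[Ch. 7 and 8]{voisin}.

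The next lemma is a form of the argument of \cite{be,schoen2,totaro}.

\begin{lemme}\label{l3} Assume that $\nu_z=0$ for every torsion class $z\in CH_1(\bar Y)$. Let $z_1,\dots,z_m$ be homologically trivial classes, spread out over the same $V$, such that $c(z_1),\dots,c(z_m)$ are linearly independent in $H^1(V,\bH)\otimes\Q$. Then the map
\[(\Q/\Z)^m\to CH_1(\bar Y)\otimes\Q/\Z\]
defined by the $z_i$ has finite kernel.
\end{lemme}

\begin{proof} Let $z$ be an integral combination of the $z_i$ with $z\otimes 1/n=0$. Then $z-nz'$ is torsion for some class $z'$, which is homologically trivial. Thus $\nu_z=n\nu_{z'}$. For $\sigma\in\Gal(k/\C(V))$, the class $\sigma z'-z'$ is torsion, so $\nu_{z'}$ is fixed by $\sigma$. It therefore descends to a dense Zariski open subset of $V$. There it is a section of the finite unramified cover of $V$ formed by the solutions of $n\nu=\nu_z$, so it extends to $V$.

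It follows that $c(z)\in nH^1(V,\bH)$. So our kernel lies in that of $(\Q/\Z)^m\to H^1(V,\bH)\otimes\Q/\Z$, which is finite because $H^1(V,\bH)$ is finitely generated.
\end{proof}

Below, $N^1H^3(\bar Y,\Z/n)$ is the group of classes which vanish at the generic point.

\begin{prop}\label{p3} In case a), the hypothesis of Lemma \ref{l3} on torsion classes holds. Moreover there are smooth rational curves $\Gamma_1,\Gamma_2,\dots$ on $\bar Y$, with normal bundle $\sO(-1)^2$, such that the classes
\[z_m=5\Gamma_m-(\deg \Gamma_m)h^2\]
have linearly independent invariants $c(z_m)$. Here $h$ is the hyperplane class.
\end{prop}

\begin{proof} The group $CH_1(\bar Y)$ is torsion-free. This is due to Bloch and Esnault, and we recall why. Let $p$ be a prime. Consider a smooth projective variety over the field of fractions of $W(\bar\F_p)$ with good ordinary reduction. Suppose that the reduction has torsion-free crystalline cohomology and a nonzero regular $3$-form. Then $N^1H^3\neq H^3$ for the geometric generic fibre, with coefficients $\Z/p$ \cite[Th. 1.2]{be}.

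There is a smooth ordinary quintic threefold over $\bar\F_p$ \cite{illusie}. Lift its coefficients to algebraically independent elements of $W(\bar\F_p)$. The resulting geometric generic fibre is isomorphic to $\bar Y$ as a scheme, so $N^1H^3(\bar Y,\Z/p)\neq H^3(\bar Y,\Z/p)$. Now $H^3(\bar Y,\Z)$ is unimodular and generated by vanishing cycles, which are conjugate up to sign under monodromy. By the Picard--Lefschetz formula, $H^3(\bar Y,\Z/p)$ is irreducible. Hence $N^1H^3(\bar Y,\Z/p)=0$. The subgroup of $CH_1(\bar Y)$ killed by $p$ is a quotient of this group \cite[\S 18]{ms}, so it is zero.

Clemens \cite{clemens} showed that a very general quintic threefold contains infinitely many smooth rational curves with normal bundle $\sO(-1)^2$, whose Abel--Jacobi invariants generate a group of infinite rank. This gives curves $\Gamma_m$ such that the $\nu_{z_m}$ are linearly independent.

It remains to see that $\nu_z$ is torsion if $c(z)$ is. The normal function corresponds to an admissible variation of mixed Hodge structure $\mathbb{E}$, which is an extension of $\Z$ by $\bH(2)$. If $c(z)$ is torsion, then $H^0(V,\mathbb{E}_\Q)\to \Q$ is bijective, because $\bH$ has no invariants under a subgroup of finite index of its monodromy group. By the theorem of the fixed part \cite{sz}, this splits $\mathbb{E}_\Q$ as a variation. So $\nu_z$ is torsion.
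\end{proof}

\begin{prop}\label{p4} In case b), the hypothesis of Lemma \ref{l3} on torsion classes holds. Moreover there are morphisms $\varphi_1,\varphi_2,\dots:E\to S_k$, with graphs $\Gamma_m$, such that the classes
\[z_m=\Gamma_m-\varphi_{m*}[E]\times 0-o\times E\]
have linearly independent invariants $c(z_m)$. Here $o$ is a point of $S(\C)$.
\end{prop}

\begin{proof} Embed $k$ in $\Omega=\bigcup \C((q^{1/e}))$ so that $E$ becomes the Tate curve $\G_m/q^\Z$, and let $u$ be the coordinate on $\G_m$.

If $nz=0$, write $nz$ as a sum of divisors of functions $f_i$ on surfaces. Up to sign, the Abel--Jacobi invariant of $z$ in $H^3(\bar Y,\Z/n)$ is represented in each complex fibre by the chain $\sum f_i^{-1}[0,\infty]$, so it belongs to $N^1$. For the first assertion it is thus enough to show that
\begin{equation}\label{eq4}
N^1H^3(\bar Y,\Z/n)\subset \NS(S)\otimes H^1(E,\Z/n).
\end{equation}

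We use the specialisation argument of Gabber \cite[Appendix]{ct}. Let $\gamma_1,\gamma_2$ be the basis of $H^1(E,\Z/n)$ given by the cover $\sqrt[n]{u}$ and the cover $\G_m/q^{n\Z}\to E$. Suppose that $\beta_1\gamma_1+\beta_2\gamma_2\in N^1$, with $\beta_i\in H^2(S,\Z/n)$. This class already vanishes at the generic point over some $\C((q^{1/e}))$. Specialise it to the generic point of $S\times\G_m$, where $\G_m$ is the identity component of the closed fibre of the N\'eron model. There $\gamma_1$ becomes $(u)$ and $\gamma_2$ becomes $0$, so
\[\beta_1\cup(u)=0\in H^3(\C(S)(u),\Z/n).\]
Taking the residue at $u=0$ shows that $\beta_1$ vanishes over $\C(S)$, that is, $\beta_1\in \NS(S)/n$. The group $\Gal(k/\C(j))$ preserves $N^1$, acts trivially on $H^2(S,\Z/n)$, and contains an element which exchanges $\gamma_1$ and $\gamma_2$ up to sign. So $\beta_2\in \NS(S)/n$ as well, and \eqref{eq4} holds.

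Every projective complex K3 surface is swept out by a non-isotrivial family of curves of geometric genus $1$ \cite{cg}. This gives a morphism $\varphi_1:E\to S_k$ such that $E\to S$ is dominant. Let $\omega$ be a nonzero holomorphic $2$-form on $S$. Its pull-back is a nonzero element of $\Omega^1_{k/\C}\otimes_k H^0(E,\Omega^1_{E/k})$, which we write
\[\varphi_1^*\omega=f(q)\,\frac{dq}{q}\wedge\frac{du}{u},\qquad f\in \Omega^*.\]
This form is regular at the generic point of the identity component of the closed fibre of the N\'eron model, because $S$ is proper. So $f$ has positive valuation.

The automorphism $q\mapsto q^m$ of $\Omega$ preserves $k$, since $j(q^m)$ is algebraic over $\C(j)$. It transforms $\varphi_1$ into a morphism $\G_m/q^{m\Z}\to S_k$. Let $\varphi_m$ be its composite with the isogeny $u\mapsto u^m$ from $E$. Then
\[\varphi_m^*\omega=m^2f(q^m)\,\frac{dq}{q}\wedge\frac{du}{u}.\]
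The series $f(q^m)$ have distinct valuations, so these forms are linearly independent over $\C$.

Spread out finitely many $\varphi_m$ to an elliptic curve $\sE_V$ over an affine curve $V$. Contraction with $\omega$ sends $c(z_m)$ to the class of $\varphi_m^*\omega$, viewed in $H^2(\sE_V,\C)$ through the Leray spectral sequence. The forms $\varphi_m^*\omega$ extend holomorphically to a smooth compactification of $\sE_V$. By mixed Hodge theory, such forms inject into $H^2(\sE_V,\C)$. Hence the $c(z_m)$ are independent.
\end{proof}

\section{Proof of Theorem \ref{t1}}\label{s4}

The coefficients of the equation \eqref{eq1} are algebraically independent over $k_0$, and $\bar K$ is algebraically closed with the cardinality of $\C$. So there is an isomorphism $\bar K\simeq \C$ which takes them to the coefficients of the given sextic or quartic and, in case b), is the identity on the field of definition of $S$. We may therefore take for $X$ the geometric generic fibre of $\bar\sX$.

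The localisation sequences give $Q_1(Y)=CH_1(\bar Y)/M$, where $M$ is generated by the images of
\[CH_1(\bar Y-Y),\qquad CH_2(\bar Z_0),\qquad CH_2(\bar Z_1).\]

\begin{lemme}\label{l4} The group $M$ is the sum of a finitely generated subgroup and a divisible one.
\end{lemme}

\begin{proof} In case a), $\bar Y-Y$ is a smooth complete intersection surface, so its Picard group is finitely generated. We have $\bar Z_1=\P^4$. The smooth quintic fourfold $\bar Z_0$ is Fano, so $CH_0(\bar Z_0)=\Z$, and it has no $H^3$. For such a variety, $CH^2$ injects into $H^4$ by Bloch--Srinivas \cite[Th. 1]{bs}.

In case b), $\bar Y-Y$ consists of $12$ copies of $S_k$. Each $\bar Z_i$ is a product $S_k\times \Sigma$ with $\Sigma$ a smooth rational surface, so $CH_*(\bar Z_i)=CH_*(S_k)\otimes CH_*(\Sigma)$. Here $CH_*(\Sigma)$ is finitely generated, and $CH_*(S_k)$ is the sum of a finitely generated group and the divisible group $A_0(S_k)$.
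\end{proof}

Fix a prime $l$, and take $\Gamma_m$ and $z_m$ as in Proposition \ref{p3} or \ref{p4}. By Lemma \ref{l3}, the subgroups $z_m\otimes\Q_l/\Z_l$ generate a divisible subgroup of infinite corank in $CH_1(\bar Y)\otimes\Q_l/\Z_l$. By Lemma \ref{l4}, $M\otimes \Q_l/\Z_l$ has finite corank. So they still generate a subgroup of infinite corank in $Q_1(Y)\otimes\Q_l/\Z_l$.

In case a), $h^2\in M$. In case b), $o\times E$ and $3\,\varphi_{m*}[E]\times 0$ are restrictions of cycles on $\bar Z_1=S_k\times\P^2$, so they lie in $M$. In both cases we conclude that
\[z_m\otimes\Q_l/\Z_l=\Gamma_m\otimes\Q_l/\Z_l\quad\text{in } Q_1(Y)\otimes\Q_l/\Z_l.\]
The $\Gamma_m$ slide, by Propositions \ref{p1} and \ref{p2}. By Lemma \ref{l2}, all these subgroups lie in the image under $\tau$ of the $l$-primary torsion subgroup $A_1(X)\{l\}$.

Thus the divisible group $A_1(X)\{l\}$ has infinite corank. It is countable, because the torsion of Chow groups does not change under extensions of algebraically closed fields \cite{lecomte}. So it is the direct sum of a countably infinite number of copies of $\Q_l/\Z_l$. As $l$ was arbitrary, Theorem \ref{t1} follows.\qed

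\end{document}
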